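\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\sD}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Weak--strong uniqueness for the thin-film equation]{Weak--strong uniqueness, stability and local well-posedness for the thin-film equation with Navier slip and a moving contact line}
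\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thin-film equation $h_t+(h^nh_{xxx})_x=0$ on the line with zero contact angle, in the range $2\le n<3$, which contains the Navier slip case $n=2$. Global weak solutions were constructed in the 1990s, but it has been unknown whether they must agree with a classical solution whose contact line moves. We show that they must. Our results are: (i) Weak--strong uniqueness: a droplet with the generic profile $\dist^{3/n}$ at its edges and with velocity in $L^1_tW^{1,\infty}$ is the only weak solution with its initial datum, with no assumption on the support of the competitor or on its shape near the contact line; (ii) Stability bounds: a nonlinear distance between solutions with different supports obeys a Gr\"onwall inequality; (iii) Well-posedness: for an open class of droplets, the weak solution is unique and classical on a short time interval.

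The proof uses a distance functional, as do Ifrim, Pineau, Tataru and Taylor for the free boundary Euler equations. The new ingredient is a pointwise coercivity inequality at the contact line which requires no smallness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a thin viscous droplet which spreads on a flat solid under the action of surface tension. At time $t$ the liquid lies below the graph of a function $h(t,\cdot)\ge0$, and its motion is described by the thin-film equation
\begin{equation}\label{tfe}
h_t+(hv)_x=0,\qquad v=h^{n-1}h_{xxx}\qquad\text{in }\{h>0\}.
\end{equation}
Here $v$ is the vertically averaged velocity, and $n$ reflects the slip law at the solid. Navier slip corresponds to $n=2$, and no slip to $n=3$. The free boundary $\partial\{h>0\}$, or \emph{contact line}, moves with the velocity $v$. On it we impose the zero contact angle condition
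\begin{equation}\label{bc}
h=h_x=0 .
\end{equation}
Throughout the paper
\[
2\le n<3,\qquad a:=3-n,\qquad \nu:=3/n,\qquad N:=n+3 .
\]

The velocity can be written as $v=-h^{n-2}G_x$, where
\[
G:=\tfrac12h_x^2-hh_{xx}
\]
acts as a pressure. The model for a moving contact line is the traveling wave $h=c\,(x-s(t))_+^{\nu}$, where $s'$ is a negative constant. For this solution $G=\frac{2n-3}{6}h_x^2$. Thus the pressure vanishes on the free boundary and is positive inside, which is the counterpart of the Taylor sign condition for an inviscid droplet.

\subsection{The Cauchy problem: solution classes and control parameter}

There are two notions of solution. The first gives global existence and says almost nothing about the free boundary.

\begin{definition}[Weak solutions]\label{d:weak}
A \emph{weak solution} on $[0,T]$ is a continuous function $h\ge0$ on $[0,T]\times\R$, with $h(0)$ compactly supported, such that:
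\begin{enumerate}
\item[(a)] $h\in L^\infty(0,T;W^{1,2}(\R))$, and $h(t)\in W^{3,2}_{loc}(\{h(t)>0\})$ for a.e.\ $t$.
\item[(b)] The flux $J:=1_{\{h>0\}}h^nh_{xxx}$ is in $L^2((0,T)\times\R)$, and $h_t+J_x=0$ in distributions.
\item[(c)] $\displaystyle\iint_{\{h>0\}}hh_{xx}^2+h^{-1}h_x^4\,dx\,dt<\infty$.
\end{enumerate}
\end{definition}

Condition (c) is an integral form of \eqref{bc}. The definition covers the standard solutions \cite{Be,Gr,DF}, which exist globally for every nonnegative, compactly supported datum in $W^{1,2}$. Indeed, those satisfy $h^{n/2}h_{xxx}\in L^2(\{h>0\})$, as well as $(h^{(1+n+\alpha)/2})_{xx}\in L^2$ and $(h^{(1+n+\alpha)/4})_x\in L^4$ for $-1<\alpha<2-n$. Since $h$ is bounded, these properties imply (b) and (c). We require neither an energy inequality nor finite speed of propagation.

The second notion describes a droplet whose edges resemble traveling waves.

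\begin{definition}[Regular solutions]\label{d:reg}
A weak solution $H$, with velocity $V=H^{n-1}H_{xxx}$, is \emph{regular} if:
\begin{enumerate}
\item[(i)] $\{H(t)>0\}$ is a bounded interval $(s_-(t),s_+(t))$ with $s_\pm\in C([0,T])$, and $H_t,H_x,\dots,H_{xxxx}$ are continuous on $\{H>0\}\subset[0,T]\times\R$.
\item[(ii)] There are positive $c_\pm\in C([0,T])$ such that, for $0\le j\le4$ and uniformly in $t$,
\[
\partial_x^jH=(1+o(1))\,\partial_x^j\big(c_\pm(t)|x-s_\pm(t)|^\nu\big)\quad\text{as }x\to s_\pm(t)\text{ in }\{H>0\}.
\]
\item[(iii)] The \emph{control parameter} $B(t):=\|V_x(t)\|_{L^\infty}$ belongs to $L^1(0,T)$.
\end{enumerate}
\end{definition}

For instance, the source-type solution of \cite{BPW} is regular on compact subintervals of $(0,\infty)$, by the expansion proved in \cite{GGO}. Theorem~\ref{t:wp} below provides many more examples.

\begin{problem}\label{prob}
If a weak solution and a regular solution have the same initial datum, do they coincide?
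\end{problem}

Scaling shows where the difficulty lies. The traveling wave is invariant under $h\mapsto\lambda^{-\nu}h(\lambda t,\lambda x)$, so short times give no smallness at the contact line. Within distance $t$ of it, a competitor could differ from the regular solution by a large factor, or break into droplets. Linear stability cannot exclude this, and there is no comparison principle.

\subsection{Historical comments}

Weak solutions were introduced by Bernis and Friedman \cite{BF}. Solutions with zero contact angle were obtained by Beretta, Bertsch and Dal Passo \cite{BBD} and by Bertozzi and Pugh \cite{BP}. It was also shown in \cite{BBD} that uniqueness fails if no contact angle is prescribed. For the Cauchy problem with $2\le n<3$ we refer to Bernis \cite{Be} and Gr\"un \cite{Gr}.

Classical solutions have been studied separately. For $n=1$, see Giacomelli, Kn\"upfer and Otto \cite{GKO}, John \cite{Jo} and Seis \cite{Se}. For Navier slip, Giacomelli, Gnann, Kn\"upfer and Otto \cite{GGKO} proved well-posedness near the traveling wave. Gnann and Wisse \cite{GW} extended this to $n\in(1,\frac32)\cup(\frac32,3)$, near the appropriate model profile. In these works, uniqueness holds among small perturbations of a given profile.

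Little has connected the two theories. De Nitti and Fischer \cite{DF} record that the only known uniqueness theorem for weak solutions with a free boundary was that of Majdoub, Masmoudi and Tayachi \cite{MMT}, for $n=1$ and a Dirac mass as datum. The closest later work we know is by Taranets and Chugunova \cite{TC}. They prove uniqueness on the torus, with moving contact points allowed, in classes defined by pointwise behavior near those points: each contact zone is either flat or has a local exponent confined to a fixed band. In our results one of the two solutions is subject to no condition of this kind.

Our use of a distance functional is motivated by the work of Ifrim, Pineau, Tataru and Taylor \cite{IPTT} on the free boundary Euler equations. They compare solutions on different domains through a nonlinear functional modeled on the linearized energy. A sign condition on the pressure supplies coercivity, and the growth of the functional is governed by pointwise quantities such as the Lipschitz norm of the velocity. Our argument has analogous features, with a different functional. We match points by mass instead of intersecting the domains, and we ask for pointwise control of only one solution.

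The latter feature is typical of the relative entropy method \cite{Da}. The entropy underlying our functional is an endpoint of the family in \cite{BBD,BP}. Mass coordinates have been used for classical thin films, for example in \cite{GIM}. The search for total derivatives which make an integrand nonnegative follows the philosophy of J\"ungel and Matthes \cite{JM}.

\subsection{An overview of the main results}

\subsubsection{Uniqueness and stability}
Our first result answers Problem~\ref{prob}.

\begin{theorem}[Weak--strong uniqueness]\label{t:uniq}
Let $2\le n<3$, and let $H$ be a regular solution on $[0,T]$. Then every weak solution $h$ on $[0,T]$ with $h(0)=H(0)$ is equal to $H$.
\end{theorem}

This follows from a stability estimate. Suppose that $h$ and $H$ have the same mass, and let $M_h(t,x)=\int_{-\infty}^xh(t,x')\,dx'$. To each $x$ in the interior of the convex hull of $\supp h(t)$ we associate the \emph{matched point} $y$, defined by $M_H(t,y)=M_h(t,x)$. The distance functional is
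\begin{equation}\label{D}
D(t):=\int H(t,y)^a\,\omega(r)\,dx,\qquad r:=\frac{h(t,x)}{H(t,y)},\qquad \omega(r):=\int_1^r(r-\tau)\tau^{a-2}\,d\tau,
\end{equation}
where the integral is taken over that convex hull. For Navier slip, $\omega(r)=r\log r-r+1$. Since $\omega(0)=1/a$, the functional also charges the dry gaps between components of $\{h>0\}$.

\begin{theorem}[Stability]\label{t:stab}
Let $H$ be regular on $[0,T]$ and let $A>0$. There are $\epsilon,C>0$, depending on $H$ and $A$, with the following property. If $h$ is a weak solution with the same mass as $H$, with $\|h_x\|_{L^\infty_tL^2_x}\le A$ and $D(0)\le\epsilon$, then
\[
\sup_{0\le t\le T}\Big(\|M_h(t)-M_H(t)\|_{L^1}+D(t)^{\frac12}\Big)\le C\Big(\|M_h(0)-M_H(0)\|_{L^1}+D(0)^{\frac12}\Big).
\]
\end{theorem}

\begin{corollary}[Continuous dependence]\label{c:cont}
Let $H$ be regular on $[0,T]$. Let $h^j$ be weak solutions with the same mass as $H$, bounded in $L^\infty_tW^{1,2}$. If the $h^j(0)$ are supported in a fixed bounded set and converge uniformly to $H(0)$, then $h^j\to H$ uniformly on $[0,T]\times\R$.
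\end{corollary}

\subsubsection{Well-posedness}
Our last result has hypotheses on the initial datum only.

\begin{theorem}[Local well-posedness in the weak class]\label{t:wp}
Let $2\le n<3$ and $h_0=(1-x^2)_+^{3/n}f$, where $\inf f>0$ and $f\in C^6([-1,1])$, or more generally $f$ belongs to the space $Y^6$ in \eqref{spaces}. Then, for some $T>0$, there is exactly one weak solution on $[0,T]$ with datum $h_0$, and this solution is regular.
\end{theorem}

Other intervals are reached by translation and scaling. The existence of the regular solution is a bounded-droplet version of the theory in \cite{GGKO,GW}, and we include a short proof. What is new is that no other weak solution exists. We make no claim about $n<2$, about higher dimensions, or about times after the solution ceases to be regular.

\subsection{Outline of the paper}
Section~\ref{s:lin} identifies the linearized energy. Section~\ref{s:mov} sets up the comparison of solutions with different supports and computes the derivative of $D$. Section~\ref{s:diff} contains the main argument and proves Theorems~\ref{t:uniq} and~\ref{t:stab} and Corollary~\ref{c:cont}. Section~\ref{s:exist} constructs regular solutions. Sections~\ref{s:mov} and~\ref{s:diff} are logically independent of Sections~\ref{s:lin} and~\ref{s:exist}.

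\section{The linearized equation}\label{s:lin}

In this section we linearize \eqref{tfe} in Lagrangian variables. The resulting energy explains the weight in \eqref{D}, and is the main input for Section~\ref{s:exist}.

For $\xi\in(-1,1)$ let
\[
\varrho=\tfrac12(1-\xi^2),\qquad s=\log\frac{1+\xi}{1-\xi},\qquad \sD=\varrho\,\partial_\xi=\partial_s .
\]
Set $\sigma=\frac12(5-3\nu)\in[\frac14,1)$, so that $a\nu=2(1-\sigma)$, and define
\begin{equation}\label{spaces}
\begin{gathered}
Z^k_\alpha=\varrho^\alpha W^{k,2}(\R,ds),\qquad Y^k=\operatorname{span}\{1,\xi\}\oplus Z^k_\sigma,\\
E_0=Z^2_{\sigma-1},\qquad E_1=Y^6 .
\end{gathered}
\end{equation}
Since $0<\sigma<1$, we have $C^k([-1,1])\subset Y^k$ for $k\ge1$, and $E_1$ is dense in $E_0$. For $k\ge1$ the space $Y^k$ is a Banach algebra, whose elements have limits at $\xi=\pm1$. Real powers act smoothly on its strictly positive elements, and $\sD$ maps $Y^{k+1}$ into $Z^k_\sigma$.

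Let $h_0=\varrho^\nu f$ with $f\in Y^6$ and $\inf f>0$. If $X(t,\xi)$ is the flow map and $u=X_\xi$, then $h(t,X)=h_0/u$ and $\partial_x=u^{-1}\partial_\xi$. Using $\sD(\varrho^\alpha g)=\varrho^\alpha(\sD-\alpha\xi)g$ and $n\nu=3$, we can write \eqref{tfe} as
\begin{equation}\label{lag}
u_t=\partial_\xi\cV(u),\qquad u(0)=1,
\end{equation}
where the velocity is
\[
\cV(u)=\Big(\frac fu\Big)^{n-1}\frac1u\big(\sD-(\nu-2)\xi\big)\frac1u\big(\sD-(\nu-1)\xi\big)\frac1u\big(\sD-\nu\xi\big)\frac fu .
\]
The map $\cV$ is smooth from $\{u\in Y^6:\inf u>0\}$ to $Y^3$. The linearization of \eqref{lag} at $u=1$ is $\varphi_t=\partial_\xi\cL\varphi$, where
\[
\cL=\cV'(1)=\sum_{j=0}^3b_j\sD^j,\qquad b_j\in Y^3,\qquad b_3=-f^n .
\]
Freezing the coefficients at $\xi=-1$ gives the operator $-f(-1)^n\pi(\sD)$, with
\[
\pi(\theta)=(\theta+\nu+1)\pi_2(\theta),\qquad \pi_2(\theta)=\theta^2+(3\nu-4)\theta+3(\nu-1)(\nu-2).
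\]
The end $\xi=1$ is obtained by reflection. The linearized energy is
\begin{equation}\label{linen}
\|\varphi\|_*^2:=\int_{-1}^1\varrho^{a\nu}|\varphi|^2\,d\xi\approx\int_{-1}^1h_0^a|\varphi|^2\,d\xi .
\end{equation}
Since $\omega(r)\sim\frac12(r-1)^2$ near $r=1$, the functional \eqref{D} is a nonlinear version of \eqref{linen}.

\begin{proposition}\label{p:gard}
The form $\mathfrak a(\varphi,\psi)=-\int\varrho^{a\nu}\,\partial_\xi(\cL\varphi)\,\overline\psi\,d\xi$ extends from $C_c^\infty$ to a bounded form on $E_0$, and for some $\kappa,C>0$,
\[
\operatorname{Re}\mathfrak a(\varphi,\varphi)\ge\kappa\|\varphi\|_{E_0}^2-C\|\varphi\|_*^2 .
\]
Moreover, $\pi$ has no zeros in the strip $\sigma-1\le\operatorname{Re}\theta\le\sigma$.
\end{proposition}

\begin{proof}
We use the symbol argument of \cite{GGKO}. Write $\varphi=\varrho^{\sigma-1}\tilde\varphi$ and $\psi=\varrho^{\sigma-1}\tilde\psi$. Two integrations by parts give
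\[
\mathfrak a(\varphi,\psi)=\sum_{i,j\le2}\int c_{ij}\,\sD^i\tilde\varphi\,\overline{\sD^j\tilde\psi}\,ds .
\]
The coefficients are continuous and have limits as $s\to\pm\infty$, and $c_{22}=f^n$. Hence $\mathfrak a$ is bounded. The limiting form at $-\infty$ has symbol $f(-1)^n\theta\pi(\theta)$, with $\theta=\sigma-1+i\tau$. Put $e=\nu-1\in(0,\frac12]$, $A_1=\frac34e(4-e)$ and $A_2=\frac34e(2-e)$. Then
\[
\theta(\theta+\nu+1)=-(\tau^2+A_1)+2i(1-e)\tau,\qquad \pi_2(\theta)=-(\tau^2+A_2)-i\tau,
\]
and therefore
\[
\operatorname{Re}\theta\pi(\theta)=(\tau^2+A_1)(\tau^2+A_2)+2(1-e)\tau^2\gtrsim1+\tau^4 .
\]
Thus $\mathfrak a$ is coercive on functions supported near either end. On a compact interval, G\aa rding's inequality applies. We combine these bounds with a partition of unity; the commutators are of lower order and compactly supported.

Finally, $\pi_2(\sigma-1)=\pi_2(\sigma)=-A_2<0$. So the zeros of $\pi_2$ are real and lie outside $[\sigma-1,\sigma]$. The remaining zero $-\nu-1$ lies outside as well.
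\end{proof}

\section{Analysis on moving domains}\label{s:mov}

In this section and the next, $H$ is a regular solution and $h$ is a weak solution with the same initial mass. By the symmetry $h\mapsto\lambda h(\lambda^nt,x)$, we may take the mass to be $1$. Implicit constants depend on $H$.

\subsection{Mass coordinates}
The function $M_h(0)-\int_0^tJ\,dt'$ has $x$ derivative $h(t)\ge0$, and it differs from $M_h(0)$ by a function which is bounded in $L^2(\R)$. It therefore equals $M_h(t)$. Consequently mass is conserved, $\partial_tM_h=-J$, and for each $\delta>0$ the set $\{\delta\le M_h\le1-\delta\}$ is bounded in $[0,T]\times\R$.

At a fixed time, $M_h$ maps the components of $\{h>0\}$ onto disjoint open intervals $I\subset(0,1)$, whose union has full measure. We use $m=M_h(t,x)=M_H(t,y)$ as a common variable. From now on $h$ and its derivatives are evaluated at $x$, while $H$, $V$ and their derivatives are evaluated at the matched point $y$. Integrals in $dx$ include the dry gaps, where $r=0$, unless they contain derivatives of $h$. We set
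\[
\hat m=\min(m,1-m),\qquad d\mu=H^{-2}dm,\qquad \partial=H^2\partial_m .
\]
Note that $dy=r\,dx$, $d\mu=rH^{-1}dx$ and $\partial g\,d\mu=g_m\,dm$. At fixed $m$ we have $\partial_tH=-HV_x$.

We describe the regular solution by the quantities
\[
p=H_x,\qquad K=HH_{xx},\qquad L=H^2H_{xxx}=H^aV,\qquad S=H^{a+1}V_x,
\]
and the deviation from it by $r$ and
\[
z=h_x-r^2p,\qquad k=Hh_{xx}-r^nK .
\]
The chain rule gives
\begin{equation}\label{rules}
\begin{gathered}
\partial H=Hp,\qquad\partial p=K,\qquad\partial K=pK+L,\qquad\partial L=apL+S,\\
\partial r=\frac zr,\qquad\partial h_x=\frac{k+r^nK}{r},\qquad\partial z=\frac kr+(r^{n-1}-r^2)K-2pz .
\end{gathered}
\end{equation}
Let $\ell=H^2/\hat m$. Definition~\ref{d:reg} implies that $H\approx\hat m^{3/N}$ and
\begin{equation}\label{sizes}
|p|\lesssim\ell,\qquad|K|\lesssim\ell^2,\qquad|L|\lesssim\ell^3,\qquad|S|\lesssim\ell^4 .
\end{equation}
It also implies that, as $\hat m\to0$ and uniformly in $t$, we have $\ell\to0$ and
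\begin{equation}\label{limits}
\frac K{p^2}\to\frac a3,\qquad\frac L{p^3}\to-\frac{a(2n-3)}9,\qquad\frac S{p^4}\to0 .
\end{equation}

\subsection{Integrability}
A single majorant will justify all of our computations. Define
\[
\cE=(Hh_{xx})^2+r^{-2}h_x^4+\ell^4(1+r^6).
\]
By \eqref{sizes} and Young's inequality,
\begin{equation}\label{major}
|Hh_{xx}|+|k|+\ell r^b(|h_x|+|z|)+\ell^2r^{3b}\lesssim\cE^{\frac12},\qquad 0\le b\le1 .
\end{equation}

\begin{lemma}\label{l:int}
We have $\int_0^T\!\!\int\cE\,d\mu\,dt<\infty$. Moreover, if $d_I=\dist(m,\partial I)$, then for a.e.\ $t$ and each interval $I$,
\begin{equation}\label{hardy}
\int_I\Big(\frac{r^{3/2}H^2}{d_I}\Big)^4d\mu\lesssim\int_Ir^{-2}h_x^4\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The first two terms of $\cE\,d\mu$ are $hh_{xx}^2\,dx$ and $h^{-1}h_x^4\,dx$, which are integrable by Definition~\ref{d:weak}(c). Next, $\ell^4d\mu\approx\hat m^{18/N-4}dm$ is integrable because $N<6$.

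The function $h^{3/2}$ vanishes at both ends of $I$, and $\partial_mh^{3/2}=\frac32h^{-1/2}h_x$. So \eqref{hardy} is Hardy's inequality in $L^4(I,dm)$ for $h^{3/2}$. Since $d_I\le\hat m$, summing \eqref{hardy} over $I$ controls the term $\ell^4r^6$.
\end{proof}

\subsection{The evolution of the distance functional}
Let $\cS(h)=h^a/(a(a-1))$ if $a<1$, and $\cS(h)=h\log h$ if $a=1$. Then $H^a\omega(r)=\cS(h)-\cS'(H)h+H^a/a$, so that
\begin{equation}\label{split}
D=\int\cS(h)\,dx+\frac1a\int H^a\,dx-\int_0^1\cS'(H)\,dm .
\end{equation}

\begin{lemma}\label{l:id}
The function $D$ is finite and absolutely continuous on $[0,T]$, and
\begin{equation}\label{id}
\frac{dD}{dt}=-\int\cQ\,d\mu-\int H^aV_x(1-r)\,dx,
\end{equation}
where
\[
\cQ:=(k+r^nK)\big(k-r^np^2-npr^{n-2}z\big).
\]
\end{lemma}

\begin{proof}
We treat the three terms of \eqref{split} in turn. Fix a smooth nondecreasing function $\vartheta$ which vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$.

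\emph{The first term.} Define $\cS_\epsilon$ by $\cS_\epsilon''(h)=\vartheta(h/\epsilon)h^{a-2}$, $\cS_\epsilon(0)=0$ and $\cS_\epsilon'(1)=\cS'(1)$. Let $g_\epsilon(h)=h\vartheta(h/\epsilon)$. Since $h\in L^2_tW^{1,2}$, $h_t\in L^2_tW^{-1,2}$ and mass is conserved, the chain rule gives
\[
\int\cS_\epsilon(h)\,dx\Big|_0^t=\iint g_\epsilon(h)h_xh_{xxx}=-\iint g_\epsilon(h)h_{xx}^2+\frac13\iint g_\epsilon''(h)h_x^4 .
\]
We have $|g_\epsilon''(h)|\lesssim h^{-1}1_{\{\epsilon\le h\le2\epsilon\}}$, so the last integral tends to zero by Definition~\ref{d:weak}(c). Also $\cS_\epsilon$ decreases to $\cS$. Hence
\begin{equation}\label{id1}
\int\cS(h)\,dx\Big|_0^t=-\iint hh_{xx}^2 .
\end{equation}

\emph{The second term.} Let $F_\delta(t,m)=\vartheta(\hat m/\delta)H^a/a$ and $\Theta_\delta=\partial_mF_\delta$, for small $\delta$. Uniformly in $\delta$, we have $|\Theta_\delta|\lesssim H^a/\hat m$ and $|\partial_m\Theta_\delta|\lesssim H^a/\hat m^2$. By \eqref{major},
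\begin{equation}\label{dom}
\begin{aligned}
\big(|\partial_m\Theta_\delta|h^{n+1}+|\Theta_\delta|h^{n-1}|h_x|\big)|h_{xx}|\,dx
&\lesssim\big(\ell^2r^n+\ell r^{n-2}|h_x|\big)|Hh_{xx}|\,d\mu\\
&\lesssim\cE\,d\mu .
\end{aligned}
\end{equation}
Since $\partial_tM_h=-J$, the chain rule yields
\[
\int F_\delta\,dx\Big|_0^t=\iint(-aV_xF_\delta-\Theta_\delta J)=-a\iint V_xF_\delta+\iint(\Theta_\delta h^n)_xh_{xx}.
\]
To justify the integration by parts, insert the factor $\vartheta(h/\epsilon)$. By \eqref{dom}, the resulting error vanishes as $\epsilon\to0$.

By \eqref{dom} and Gr\"onwall's inequality, $\int F_\delta\,dx$ is bounded uniformly in $t$ and $\delta$. Monotone and dominated convergence now give
\begin{equation}\label{id2}
\frac1a\int H^a\,dx\Big|_0^t=-\iint H^aV_x+\iint(\Theta h^n)_xh_{xx},\qquad\Theta=H^{1-n}p .
\end{equation}

\emph{The third term.} Since $H^{a-1}\in L^1(dm)$ and $B\in L^1$, we can differentiate under the integral:
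\begin{equation}\label{id3}
\frac d{dt}\int_0^1\cS'(H)\,dm=-\int_0^1H^{a-1}V_x\,dm=-\int H^aV_x\,r\,dx .
\end{equation}

It remains to observe that $\Theta h^n=Hpr^n$. By \eqref{rules},
\[
\big(hh_{xx}^2-(\Theta h^n)_xh_{xx}\big)dx=Hh_{xx}\big(Hh_{xx}-(p^2+K)r^n-npr^{n-2}z\big)d\mu=\cQ\,d\mu .
\]
Combining this with \eqref{id1}--\eqref{id3} proves \eqref{id}.
\end{proof}

\section{Difference estimates and uniqueness}\label{s:diff}

The goal of this section is the following bound.

\begin{theorem}[Difference bounds]\label{t:diff}
Let $\|h_x\|_{L^\infty_tL^2_x}\le A$. There are constants $\epsilon_0,\kappa,C>0$ and a function $\zeta\in C_c^\infty(0,1)$ which equals $1$ on $[\frac14,\frac34]$, all depending only on $H$ and $A$, such that the following holds. For a.e.\ $t$ with $D(t)\le\epsilon_0$, we have $\frac12\le r\le2$ on $\supp\zeta$, and
\begin{equation}\label{gron}
\frac{dD}{dt}+\kappa\,\cD\le C(1+B)D,\qquad\cD:=\int\zeta^2\big(k^2+z^2+(r-1)^2\big)\,d\mu .
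\end{equation}
\end{theorem}

The density $\cQ$ in \eqref{id} has no sign, and near the contact line $r$ may take any value in $[0,\infty)$. We will add to $\cQ$ a total derivative $\partial\cF$ which makes it coercive there for all values of $r$, $z$ and $k$. We then check that $\partial\cF$ integrates to zero, even if $\{h>0\}$ has infinitely many components.

\subsection{The corrector}
We use the functions
\[
\Phi(r)=\frac{r^N-1}N-\frac{r^{2n}-1}{2n},\qquad q(r)=r^{2n-3}-r^n,\qquad\Psi(r)=\int_r^1\tau^{n-1}q(\tau)\,d\tau .
\]
Note that $\Phi'=-r^2q$, and that $\Phi>0$ for $r\ne1$. We also set
\[
\Gamma=p^2-K,\qquad\Pi=(n+1)p^3-npK-L,\qquad c=\frac{n^2}{8(n-1)} .
\]
The corrector is
\[
\cF=\cF_1+1_{\{r<1\}}\cF_2+\lambda p^3\Phi,
\]
where
\begin{align*}
\cF_1&=\Gamma(r^{n+1}h_x-p)+\frac12pK(r^{2n}-1)-\Pi\,\frac{r^N-1}N+\frac{p^3}3,\\
\cF_2&=c\Big[p^2rq\,z+p^3\Big(\frac n2\Psi-2\Phi\Big)+2pK\Phi\Big],
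\end{align*}
and
\[
\lambda=\lambda_+:=\frac{2an}5\quad\text{if }r\ge1,\qquad\lambda=\lambda_-:=(n+1)\Big(\frac n3-c\Big)\quad\text{if }r<1 .
\]
The first piece removes the terms which are linear in $k$ and $z$. The second restores a positive coefficient of $z^2$ for small $r$. The third encodes a Hardy inequality. Both $\cF_2$ and $\Phi$ vanish at $r=1$. Hence, for a.e.\ $t$, $\cF$ is locally Lipschitz on each interval $I$, and its derivative may be computed separately on $\{r\ge1\}$ and $\{r<1\}$. Define
\begin{equation}\label{R}
\cR:=\cQ+\partial\cF-S\,\frac{r^N-1}N .
\end{equation}

\begin{lemma}\label{l:alg}
Almost everywhere,
\begin{equation}\label{squares}
\cR=\hat k^2+Pz^2-\lambda p^3rq\,z+U .
\end{equation}
For $r\ge1$ the terms are
\begin{gather*}
\hat k=k-\frac n2pr^{n-2}z,\qquad P=r^{n-1}\Big((n+1)\Gamma-\frac{n^2}4p^2r^{-a}\Big),\\
U=\big[3\lambda_+p^2K-n(\Gamma K+pL)\big]\Phi .
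\end{gather*}
For $r<1$ they are
\begin{gather*}
\hat k=k-\frac n2pr^{n-2}z+\frac c2p^2q,\qquad P=(n+1)(\Gamma-cp^2)r^{n-1},\\
U=\big[3\lambda_-p^2K-n(\Gamma K+pL)+2c(K^2+pL)\big]\Phi+cp^2K\Upsilon-\frac{c^2}4p^4q^2,
\end{gather*}
with
\[
\Upsilon=\frac{(n-2)r^aq^2+(n^2-5n+8)\Phi}{2(n-1)} .
\]
\end{lemma}

\begin{proof}
From \eqref{rules} we obtain
\begin{gather*}
\partial\Gamma=pK-L,\qquad\partial(pK)=K^2+p^2K+pL,\\
\partial\Pi=(2n+3)p^2K-nK^2-3pL-S .
\end{gather*}
Since $h_x=z+r^2p$, it follows that
\begin{align*}
\partial(\Gamma r^{n+1}h_x)&=\Gamma r^n(k+r^nK)+(n+1)\Gamma r^{n-1}z^2+\Pi r^{n+1}z+r^N(p^2K-pL),\\
\partial\big(\tfrac12pKr^{2n}\big)&=npKr^{2n-2}z+\tfrac12r^{2n}(K^2+p^2K+pL),\\
-\partial\big(\Pi r^N/N\big)&=-\Pi r^{n+1}z-r^N\partial\Pi/N,\\
\partial\big(\tfrac13p^3-\Gamma p-\tfrac12pK+\Pi/N\big)&=\big(\tfrac nN-\tfrac12\big)(\Gamma K+pL)-S/N .
\end{align*}
The left sides add up to $\partial\cF_1$. We also have
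\[
\cQ+\Gamma r^n(k+r^nK)=k^2-npr^{n-2}zk-npKr^{2n-2}z-r^{2n}K^2 .
\]
Summing these identities gives
\begin{equation}\label{F1}
\begin{aligned}
\cQ+\partial\cF_1={}&k^2-npr^{n-2}zk+(n+1)\Gamma r^{n-1}z^2\\
&-n(\Gamma K+pL)\Phi+S\,\frac{r^N-1}N .
\end{aligned}
\end{equation}
Moreover, $\partial(p^3\Phi)=3p^2K\Phi-p^3rqz$. Completing the square in $k$ proves the lemma for $r\ge1$.

For $r<1$ we use $r^n-r^3=r^aq$ to compute
\begin{align*}
\partial(p^2rqz)&=p^2qk+p^2\frac{(rq)'}rz^2+2(pK-p^3)rqz+p^2Kr^aq^2,\\
\partial\big(p^3(\tfrac n2\Psi-2\Phi)\big)&=p^3\big(2rq-\tfrac n2r^{n-2}q\big)z+3p^2K\big(\tfrac n2\Psi-2\Phi\big),\\
\partial(2pK\Phi)&=-2pKrqz+2(K^2+p^2K+pL)\Phi .
\end{align*}
We have $r^aq^2=N\Phi-3(n-1)\Psi$, because both sides vanish at $r=1$ and have the same derivative. Therefore $r^aq^2+\frac{3n}2\Psi-4\Phi=\Upsilon$, and
\[
\partial\cF_2=c\Big[p^2qk+p^2\frac{(rq)'}rz^2-\frac n2p^3r^{n-2}qz+p^2K\Upsilon+2(K^2+pL)\Phi\Big].
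\]
We add this to \eqref{F1} and use
\[
k^2-npr^{n-2}zk+cp^2qk=\hat k^2-\frac{n^2}4p^2r^{2n-4}z^2+\frac n2cp^3r^{n-2}qz-\frac{c^2}4p^4q^2 .
\]
The terms $p^3r^{n-2}qz$ cancel. Since $(rq)'/r=2(n-1)r^{2n-4}-(n+1)r^{n-1}$, the terms $p^2r^{2n-4}z^2$ cancel too, by the choice of $c$. What remains is \eqref{squares}.
\end{proof}

\subsection{Coercivity at the contact line}
We need two inequalities in one variable.

\begin{lemma}\label{l:elem}
We have
\[
q^2\le2a\Phi\quad\text{for }0\le r\le1,\qquad r^aq^2\le\frac53\Big(n+1-\frac{3n}4r^{-a}\Big)\Phi\quad\text{for }r\ge1 .
\]
\end{lemma}

\begin{proof}
Let $r<1$, $\rho=r^a$ and $b=2n/a$. Since $n\ge2$, we have $b\ge4$. The weight $1-\tau$ on $[\rho,1]$ has total mass $\frac12(1-\rho)^2$ and mean $\frac13(1+2\rho)\ge\rho^{2/3}$. By Jensen's inequality,
\[
2a\Phi=2\int_\rho^1\tau^{b-1}(1-\tau)\,d\tau\ge(1-\rho)^2\rho^{\frac23(b-1)}\ge(1-\rho)^2\rho^{b-2}=q^2 .
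\]

Let $r\ge1$. Then $r^aq^2=r^N(1-r^{-a})^2$ has derivative $g\Phi'$, where
\[
g(r)=N(1-r^{-a})+2ar^{-a}
\]
is increasing. Hence $r^aq^2\le g\Phi$. The inequality $g\le\frac53(n+1-\frac{3n}4r^{-a})$ is affine in $r^{-a}$, and it holds for $r^{-a}=0$ and for $r^{-a}=1$.
\end{proof}

The next proposition is the heart of the proof. The sign of the pressure enters through the coefficient $\Gamma-cp^2=G-(c-\frac12)p^2$, where $G$ is the pressure of $H$. For Navier slip, this coefficient is exactly $G$.

\begin{proposition}\label{p:coer}
There are $\kappa_0>0$ and $m_0\in(0,\frac14)$, independent of $h$, such that
\[
\cR\ge\kappa_0\,p^4\Phi(r)\qquad\text{a.e.\ on }\{\hat m\le m_0\}.
\]
\end{proposition}

\begin{proof}
If $P>0$, then \eqref{squares} gives
\begin{equation}\label{lower}
\cR\ge U-\frac{\lambda^2p^6r^2q^2}{4P}.
\end{equation}
We first evaluate the right side when $K/p^2$ and $L/p^3$ equal their limits in \eqref{limits}. By homogeneity we may take $p=1$. Then
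\[
K=\frac a3,\qquad\Gamma=\frac n3,\qquad\Gamma K+L=\frac{a^2}9,\qquad K^2+L=-\frac{a(n-2)}3 .
\]

\emph{The case $r\ge1$.} Here $P=\frac n3r^{n-1}(n+1-\frac{3n}4r^{-a})\gtrsim r^{n-1}$. Lemma~\ref{l:elem} gives $r^2q^2/P\le5\Phi/n$. The right side of \eqref{lower} is therefore at least
\[
\Big(a\lambda_+-\frac{na^2}9-\frac{5\lambda_+^2}{4n}\Big)\Phi=na^2\Big(\frac15-\frac19\Big)\Phi .
\]

\emph{The case $r<1$.} Here $P=\lambda_-r^{n-1}$. Write $n=2+s$ with $0\le s<1$. Then $c=\frac12+\frac{s^2}{8(1+s)}$, so that
\[
\frac12\le c\le\frac12+\frac s{16},\qquad\lambda_-\ge(3+s)\Big(\frac16+\frac{13s}{48}\Big)\ge\frac12+\frac{47s}{48}>0 .
\]
Lemma~\ref{l:elem} gives $q^2\le2a\Phi$ and $r^2q^2/P\le2a\Phi/\lambda_-$. Also $\Upsilon\ge\upsilon\Phi$, where
\[
\upsilon=\frac{s^2-s+2}{2(1+s)}\ge\max\Big(0,1-\frac{3s}2\Big).
\]
The right side of \eqref{lower} is therefore at least $a\Phi$ times
\[
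\frac{\lambda_-}2-\frac{na}9-\frac{2cs}3+\frac{c\upsilon}3-\frac{c^2}2 .
\]
Bounding the five terms in order, we find that this number is at least
\[
\Big(\frac14+\frac{47s}{96}\Big)-\frac{2-s}9-\frac{3s}8+\Big(\frac16-\frac s4\Big)-\Big(\frac18+\frac s{30}\Big)=\frac{100-83s}{1440}\ge\frac{17}{1440}.
\]

\emph{Perturbation.} Now change $K/p^2$ and $L/p^3$ by at most $\epsilon$. This multiplies $P$ by $1+O(\epsilon)$, uniformly in $r$. It changes $U$ by $O(\epsilon)p^4\Phi$, because $0\le\Upsilon\lesssim\Phi$ for $r<1$. The last term in \eqref{lower} was shown to be $O(p^4\Phi)$, so it also changes by $O(\epsilon)p^4\Phi$. The proposition follows from \eqref{limits}.
\end{proof}

\subsection{The boundary terms}
We now show that the corrector contributes nothing at the free boundary of the weak solution, wherever that boundary may be.

\begin{lemma}\label{l:bdry}
For a.e.\ $t$, we have $\partial\cF\in L^1(d\mu)$ and $\int\partial\cF\,d\mu=0$.
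\end{lemma}

\begin{proof}
Fix a time at which $\int\cE\,d\mu<\infty$. By \eqref{sizes}, \eqref{major} and Lemma~\ref{l:alg}, each of $\cQ$, $\cR$ and $S(r^N-1)$ is $O(\cE)$. By \eqref{R}, so is $\partial\cF$.

Let $\cF_0(m)$ be the value of $\cF$ at $r=0$. It is a linear combination of $p^3$, $pK$ and $L$ with constant coefficients. Thus $\cF_0=O(\ell^3)$ vanishes at $m=0$ and $m=1$, and $\partial\cF_0=O(\ell^4)$. It follows that $\int\partial\cF_0\,d\mu=0$.

In $\cF$, the factor $h_x$ is multiplied by powers of $r$ with exponents in $[2,4]$. The remaining nonconstant powers of $r$ have exponents in $[3,6]$. Hence
\[
|\cF-\cF_0|\lesssim\ell^2(r^2+r^4)|h_x|+\ell^3(r^3+r^6)\lesssim r^{\frac32}\cE^{\frac34}.
\]
By H\"older's inequality and \eqref{hardy}, on each interval $I$ we have
\[
\int_I\frac{|\cF-\cF_0|}{d_I}\,dm\lesssim\int_I\frac{r^{3/2}H^2}{d_I}\,\cE^{\frac34}\,d\mu<\infty .
\]
The function $\cF-\cF_0$ belongs to $W^{1,1}(I)$, so it has limits at both ends of $I$. The last bound forces these limits to vanish. Thus $\int_I\partial(\cF-\cF_0)\,d\mu=0$, and we conclude by summing over $I$.
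\end{proof}

\subsection{Difference estimates}

\begin{proof}[Proof of Theorem~\ref{t:diff}]
We combine \eqref{id}, \eqref{R} and Lemma~\ref{l:bdry}. Since $S\,d\mu=H^aV_x\,r\,dx$, we obtain
\begin{equation}\label{final}
\frac{dD}{dt}=-\int\cR\,d\mu-\int H^aV_x\Lambda(r)\,dx,\qquad\Lambda(r)=\frac{r^{N+1}-(N+1)r+N}N .
\end{equation}
There is a constant $C_n$ such that
\begin{equation}\label{Lambda}
0\le\Lambda\le C_n\,\omega\quad\text{for }0\le r\le2,\qquad0\le\Lambda\le C_n\,r\Phi\quad\text{for }r\ge2 .
\end{equation}
By \eqref{limits}, we may decrease $m_0$ so that $C_n|S|\le\kappa_0p^4$ on $\{\hat m\le m_0\}$. Choose $\zeta\in C_c^\infty(0,1)$ with $0\le\zeta\le1$, equal to $1$ on $\{\hat m\ge m_0\}$, and supported on an interval.

\emph{Step 1: Closeness in the interior.} By the Cauchy--Schwarz inequality,
\[
|h^{3/2}(x_1)-h^{3/2}(x_2)|\le\tfrac32A\,|M_h(x_1)-M_h(x_2)|^{\frac12}.
\]
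So $r$ is a continuous function of $m$ near $\supp\zeta$, with a modulus of continuity depending only on $H$ and $A$. Suppose that $r\notin[\frac12,2]$ somewhere on $\supp\zeta$. Then $|r-1|\ge\frac14$ on an interval whose length is bounded from below. There $\omega(r)/r\gtrsim1$, and consequently
\[
D\ge\int H^{a-1}\frac{\omega(r)}r\,dm\gtrsim_A1 .
\]
Thus, for small $\epsilon_0$, the condition $D\le\epsilon_0$ implies
\begin{equation}\label{close}
\tfrac12\le r\le2\ \text{ on }\supp\zeta,\qquad\int_{\supp\zeta}(r-1)^2\,d\mu\lesssim D .
\end{equation}

\emph{Step 2: The first integral in \eqref{final}.} By Lemma~\ref{l:alg} and \eqref{close}, on $\supp\zeta$ we have
\[
\cR\ge\tfrac12k^2-C\big(z^2+(r-1)^2\big),\qquad|\partial z|\lesssim|k|+|z|+|r-1| .
\]
Since $2z=\partial(r^2-1)$, an integration by parts gives
\[
\int\zeta^2z^2\,d\mu=-\frac12\int(r^2-1)\,\partial(\zeta^2z)\,d\mu\lesssim\int\zeta\,|r-1|\big(|k|+|z|+|r-1|\big)\,d\mu .
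\]
Hence $\int\zeta^2z^2\,d\mu\le\delta\int\zeta^2k^2\,d\mu+C_\delta D$ for every $\delta>0$. We apply these bounds to $\zeta^2\cR$, and Proposition~\ref{p:coer} to $(1-\zeta^2)\cR$. The result is
\begin{equation}\label{step2}
\int\cR\,d\mu\ge\kappa\,\cD-CD+\kappa_0\int(1-\zeta^2)p^4\Phi\,d\mu .
\end{equation}

\emph{Step 3: The second integral in \eqref{final}.} By \eqref{Lambda}, the region $\{r\le2\}$, which includes the dry gaps, contributes at most $C_nBD$. On $\{r>2\}$ we have $\zeta=0$ by \eqref{close}, and
\[
H^a|V_x|\Lambda\,dx=|S|\,\frac\Lambda r\,d\mu\le\kappa_0p^4\Phi\,d\mu .
\]
This is absorbed by the last term of \eqref{step2}, which proves \eqref{gron}.
\end{proof}

\subsection{Stability and uniqueness}
The functional $D$ does not see translations, so the position of the droplet has to be estimated separately.

\begin{proof}[Proof of Theorem~\ref{t:stab}]
If $D(0)$ is small enough, then Theorem~\ref{t:diff}, the continuity of $D$ and Gr\"onwall's inequality show that $D\le\epsilon_0$ on $[0,T]$, and that
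\begin{equation}\label{Dbound}
\sup_{[0,T]}D+\int_0^T\cD\,dt\le CD(0).
\end{equation}

Let $g(t,m)=x-y$ be the displacement between matched points. Then
\[
\|M_h-M_H\|_{L^1(dx)}=\|g\|_{L^1(dm)},
\]
since both sides measure the area between the graphs of $M_h$ and $M_H$. Take $\zeta_0\in C_c^\infty(\frac14,\frac34)$ with integral $1$, let $\mathcal Z(m)=\int_0^m\zeta_0$, and set
\[
\beta(t)=\int_0^1\zeta_0\,g\,dm=\int_\R\mathcal Z(M_H(t,x))-\mathcal Z(M_h(t,x))\,dx .
\]
Using $\partial_tM_h=-J$ and integrating by parts once, we get
\[
\beta'=\int_0^1\big(\zeta_0'H^n+n\zeta_0H^{n-2}H_x\big)H_{xx}-\big(\zeta_0'h^n+n\zeta_0h^{n-2}h_x\big)h_{xx}\,dm .
\]
On $\supp\zeta_0$ we have
\[
|h-H|+|h_x-H_x|+|h_{xx}-H_{xx}|\lesssim|r-1|+|z|+|k| .
\]
Therefore $|\beta'|\lesssim\cD^{1/2}+\cD$, and \eqref{Dbound} gives
\begin{equation}\label{beta}
|\beta(t)|\le C\big(\|M_h(0)-M_H(0)\|_{L^1}+D(0)^{\frac12}\big).
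\end{equation}

As a function of $x$, the displacement has derivative $1-r$. Integrating from a point where $m=\frac12$ and using Fubini's theorem, we obtain
\[
\|g\|_{L^1(dm)}\lesssim|\beta|+\int\hat m\,|1-r|\,dx\lesssim|\beta|+\int H^a|1-r|\,dx .
\]
Here we used $\hat m\approx H^{N/3}\lesssim H^a$. For $r\notin[\frac12,2]$ we have $|1-r|\lesssim\omega$. For $r\in[\frac12,2]$ we have $|1-r|\lesssim\omega^{1/2}$ and $dx\le2\,dy$. The last integral is therefore $O(D+D^{1/2})$. Together with \eqref{Dbound} and \eqref{beta}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:uniq}]
Here $D(0)=0$ and $M_h(0)=M_H(0)$. Theorem~\ref{t:stab} gives $M_h=M_H$, and hence $h=H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cont}]
By \eqref{split} and dominated convergence, the initial distances $D^j(0)$ tend to zero. So do the norms $\|M_{h^j}(0)-M_H(0)\|_{L^1}$. We now apply Theorem~\ref{t:stab}, together with the interpolation inequality
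\[
\|w_x\|_{L^\infty}\lesssim\|w\|_{L^1}^{1/5}\|w_{xx}\|_{L^2}^{4/5}
\]
for $w=M_{h^j}(t)-M_H(t)$.
\end{proof}

\section{Construction of regular solutions}\label{s:exist}

In this section we prove Theorem~\ref{t:wp}. In view of Theorem~\ref{t:uniq}, it suffices to construct a regular solution. We return to the notation of Section~\ref{s:lin}, and treat \eqref{lag} as a fully nonlinear parabolic equation in $E_0$.

\subsection{The linear semigroup}

\begin{lemma}\label{l:gen}
The operator $\partial_\xi\cL$, with domain $E_1$, generates an analytic semigroup on $E_0$.
\end{lemma}

\begin{proof}
Use the inner product of \eqref{linen} to embed $E_0$ in its antidual $E_0'$. Let $\mathcal A:E_0\to E_0'$ be the operator associated with $\mathfrak a$. By Proposition~\ref{p:gard} and the theory of coercive forms \cite[Section 3.6]{Ta}, $-\mathcal A$ generates an analytic semigroup on $E_0'$, and $\mathcal A+C:E_0\to E_0'$ is an isomorphism. Conjugating by this isomorphism gives an analytic semigroup on $E_0$. Its generator is $\partial_\xi\cL$, with domain
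\[
\{\varphi\in E_0:\partial_\xi\cL\varphi\in E_0\}.
\]
This domain contains $E_1$, and it remains to prove the opposite inclusion.

Let $\varphi$ be in the domain. Then $\sD\cL\varphi\in Z^2_\sigma$, so $\cL\varphi\in Y^3$ by Hardy's inequality. Solving this relation for $\sD^3\varphi$ and iterating shows that $\varphi\in Z^6_{\sigma-1}$.

We improve the weight near $\xi=-1$; the other end is symmetric. Since $\pi(0)\ne0$, there is a constant $\varphi_*$ with $-f(-1)^n\pi(0)\varphi_*=(\cL\varphi)(-1)$. Let $\tilde\varphi=\chi(\varphi-\varphi_*)$, where $\chi$ is a smooth cutoff equal to $1$ for $s\le-1$ and to $0$ for $s\ge0$. Then
\[
\pi(\sD)\tilde\varphi=g+\sum_{j=0}^3\tilde b_j\sD^j\tilde\varphi,
\]
where $g$ and the $\tilde b_j$ belong to $e^{\sigma s}W^{3,2}$ and are supported in $s\le1$.

Suppose that $\tilde\varphi\in e^{\alpha s}W^{6,2}$ for some $\alpha\in[\sigma-1,\sigma)$. Then the right side belongs to $e^{\alpha's}W^{3,2}$, with $\alpha'=\min(\alpha+\sigma,\sigma)$. By Proposition~\ref{p:gard}, $1/\pi$ is holomorphic and $O((1+|\theta|)^{-3})$ on the strip $\alpha\le\operatorname{Re}\theta\le\alpha'$. Shifting the contour in the Fourier--Laplace inversion formula gives $\tilde\varphi\in e^{\alpha's}W^{6,2}$. Starting from $\alpha=\sigma-1$, we reach $\alpha=\sigma$ in finitely many steps. Hence $\varphi\in Y^6$.
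\end{proof}

\subsection{The nonlinear problem}
We use the following result \cite[Theorem 8.1.1]{Lu}. Let $E_1$ be densely embedded in $E_0$, let $O\subset E_1$ be open, and let $F:O\to E_0$ be smooth. Suppose that for every $u\in O$ the operator $F'(u)$, with domain $E_1$, generates an analytic semigroup on $E_0$. Then, for $u_0\in O$ and $0<\alpha<1$, the problem $u_t=F(u)$, $u(0)=u_0$ has a solution on some interval $[0,T]$, with
\begin{equation}\label{lun}
u\in C([0,T];O)\cap C^1([0,T];E_0),\qquad\|u_t(t)\|_{(E_0,E_1)_{\alpha,\infty}}\lesssim t^{-\alpha}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:wp}]
After multiplying $f$ by a constant, we may write $h_0=\varrho^\nu f$. We take $F=\partial_\xi\cV$, and let $O$ be a small neighborhood of $u_0=1$ in $E_1$ on which $u\ge\frac12$. The generation property holds at $u=1$ by Lemma~\ref{l:gen}, and on $O$ by perturbation. We obtain a solution of \eqref{lag} which satisfies \eqref{lun} with some $\alpha\in(1-\sigma,1)$. Define
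\[
X(t,\xi)=\xi+\int_0^t\cV(u)\,dt',\qquad s_\pm(t)=X(t,\pm1),\qquad H(t,X(t,\xi))=\frac{h_0(\xi)}{u(t,\xi)},
\]
and set $H=0$ outside $(s_-,s_+)$. Then $X_\xi=u$ and $V(t,X)=\cV(u)=X_t$. Since $H(t)\,dx$ is the image of $h_0\,d\xi$ under $X(t)$, the equation $H_t+(HV)_x=0$ holds in distributions on $(0,T)\times\R$.

For $0\le j\le4$ we have $\partial_x^jH=\varrho^{\nu-j}g_j$, with $g_j\in C([0,T];Y^{6-j})$. The boundary values are
\[
g_j(t,\pm1)=(\mp1)^j\nu(\nu-1)\cdots(\nu-j+1)\,(fu^{-1-j})(t,\pm1).
\]
Moreover, $|X-s_\pm|=u(t,\pm1)\varrho\,(1+O(\varrho^\sigma))$ near $\xi=\pm1$. This gives (i) and (ii) of Definition~\ref{d:reg}, with $c_\pm=(fu^{-1-\nu})(t,\pm1)$. The flux $HV$ is bounded, and $HH_{xx}^2+H^{-1}H_x^4\lesssim\varrho^{3\nu-4}$ is integrable because $\nu>1$. Thus $H$ is a weak solution.

It remains to bound the control parameter. For $\varphi\in E_1$ we have $|\varphi|\lesssim\varrho^{\sigma-1}\|\varphi\|_{E_0}$. Near $\xi=\pm1$ we also have $|\varphi-\varphi(\pm1)|\lesssim\varrho^\sigma\|\varphi\|_{E_1}$. Hence
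\[
\|\varphi\|_{L^\infty}\lesssim\delta^{\sigma-1}\|\varphi\|_{E_0}+\delta^\sigma\|\varphi\|_{E_1},\qquad0<\delta\le\tfrac12 .
\]
Optimizing in $\delta$ gives $\|\varphi\|_{L^\infty}\lesssim\|\varphi\|_{E_0}^\sigma\|\varphi\|_{E_1}^{1-\sigma}$. Since $\alpha>1-\sigma$, it follows that $(E_0,E_1)_{\alpha,\infty}\subset L^\infty$. As $V_x=u_t/u$, the bound \eqref{lun} yields $B(t)\lesssim t^{-\alpha}$, which is integrable. Therefore $H$ is regular, and by Theorem~\ref{t:uniq} it is the only weak solution with datum $h_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} E.~Beretta, M.~Bertsch and R.~Dal Passo, \emph{Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation}, Arch. Rational Mech. Anal. 129 (1995), 175--200.

\bibitem{Be} F.~Bernis, \emph{Finite speed of propagation for thin viscous flows when $2\le n<3$}, C. R. Acad. Sci. Paris S\'er. I Math. 322 (1996), 1169--1174.

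\bibitem{BF} F.~Bernis and A.~Friedman, \emph{Higher order nonlinear degenerate parabolic equations}, J. Differential Equations 83 (1990), 179--206.

\bibitem{BPW} F.~Bernis, L.~A.~Peletier and S.~M.~Williams, \emph{Source type solutions of a fourth order nonlinear degenerate parabolic equation}, Nonlinear Anal. 18 (1992), 217--234.

\bibitem{BP} A.~L.~Bertozzi and M.~Pugh, \emph{The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions}, Comm. Pure Appl. Math. 49 (1996), 85--123.

\bibitem{Da} C.~M.~Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{DF} N.~De Nitti and J.~Fischer, \emph{Sharp criteria for the waiting time phenomenon in solutions to the thin-film equation}, arXiv:1907.05342.

\bibitem{GGKO} L.~Giacomelli, M.~V.~Gnann, H.~Kn\"upfer and F.~Otto, \emph{Well-posedness for the Navier-slip thin-film equation in the case of complete wetting}, J. Differential Equations 257 (2014), 15--81.

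\bibitem{GGO} L.~Giacomelli, M.~V.~Gnann and F.~Otto, \emph{Regularity of source-type solutions to the thin-film equation with zero contact angle and mobility exponent between $3/2$ and $3$}, European J. Appl. Math. 24 (2013), 735--760.

\bibitem{GKO} L.~Giacomelli, H.~Kn\"upfer and F.~Otto, \emph{Smooth zero-contact-angle solutions to a thin-film equation around the steady state}, J. Differential Equations 245 (2008), 1454--1506.

\bibitem{GIM} M.~V.~Gnann, S.~Ibrahim and N.~Masmoudi, \emph{Stability of receding traveling waves for a fourth order degenerate parabolic free boundary problem}, arXiv:1704.06596.

\bibitem{GW} M.~V.~Gnann and A.~C.~Wisse, \emph{Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime}, arXiv:2310.20400.

\bibitem{Gr} G.~Gr\"un, \emph{Droplet spreading under weak slippage: existence for the Cauchy problem}, Comm. Partial Differential Equations 29 (2004), 1697--1744.

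\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru and M.~A.~Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, arXiv:2309.05625.

\bibitem{Jo} D.~John, \emph{On uniqueness of weak solutions for the thin-film equation}, arXiv:1310.6222.

\bibitem{JM} A.~J\"ungel and D.~Matthes, \emph{An algorithmic construction of entropies in higher-order nonlinear PDEs}, Nonlinearity 19 (2006), 633--659.

\bibitem{Lu} A.~Lunardi, \emph{Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, Basel, 1995.

\bibitem{MMT} M.~Majdoub, N.~Masmoudi and S.~Tayachi, \emph{Uniqueness for the thin-film equation with a Dirac mass as initial data}, Proc. Amer. Math. Soc. 146 (2018), 2623--2635.

\bibitem{Se} C.~Seis, \emph{The thin film equation close to self-similarity}, arXiv:1709.01306.

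\bibitem{Ta} H.~Tanabe, \emph{Equations of evolution}, Pitman, London, 1979.

\bibitem{TC} R.~Taranets and M.~Chugunova, \emph{Contact-point behaviour and uniqueness of weak solutions to the thin-film equation}, arXiv:2612.00506.

\end{thebibliography}

\end{document}
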